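# The modular Chevalley–Shephard–Todd theorem via a McKay correspondence for wild quotients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a finite group $G$ act linearly on a polynomial ring $S$ over any field, and let $W$ be the subgroup generated by pseudo-reflections. We show that the indecomposable graded $S^G$-summands of $S$, up to shift, correspond bijectively to the irreducible representations of $G/W$. This proves Broer's conjecture: $S^G$ is a polynomial ring if and only if $G=W$ and $S^G$ is a direct summand of $S$. It also gives a structure theorem for all modular reflection groups and a classification of the $F$-regular linear quotient singularities. For nonlinear actions of prime order, we prove the conjecture of Király and Lütkebohmert.

## 1. Introduction

Let $k$ be a field, $V$ a finite-dimensional vector space and $G\subset \mathrm{GL}(V)$ a finite group. Put $S=\operatorname{Sym}(V^*)$ and $R=S^G$. A *pseudo-reflection* is an element $s$ with $\operatorname{rank}(s-1)=1$. Let $W$ be the normal subgroup generated by the pseudo-reflections in $G$.

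If $|G|$ is invertible in $k$, then $R$ is a polynomial ring exactly when $G=W$ (Shephard–Todd [ST], Chevalley [Cv], Serre [Se]). In general, $G=W$ is necessary but not sufficient [Se]. A second necessary condition is that $R$ be a direct summand of the $R$-module $S$. This condition is automatic when $|G|$ is invertible. Broer [Br1] conjectured in 2005 that the two conditions together are sufficient. For $p$-groups in characteristic $p$, this is equivalent to a conjecture of Shank and Wehlau [SW].

### Previous results

Broer proved his conjecture for irreducible representations [Br2], using the Kemper–Malle classification [KM], and for abelian groups [Br3]. Groups without transvections were treated by Chen (see [Ch, §1]), certain $p$-groups by Kummini and Mondal [KuM], and permutation groups by Maithani [Ma].

The strongest results are in Chen's preprint [Ch] of October 2026. It proves the conjecture for all $p$-groups. It also proves it for groups having a subgroup of index prime to $p$ with polynomial invariants, and deduces the Kemper–Malle conjecture. That preprint says that Broer's conjecture will be treated in a separate paper. I know of no available proof of the general case.

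### New results

**Theorem 1 (Broer's conjecture).** *The ring $R$ is a polynomial ring if and only if $G$ is generated by pseudo-reflections and $R$ is a direct summand of $S$.*

This follows from a stronger theorem, which has no hypothesis on $G$ or $k$.

**Theorem 2 (McKay correspondence).** *There are indecomposable graded $R$-modules $M_\rho$, indexed by the isomorphism classes of simple $k[G/W]$-modules $\rho$, such that*
$$
S\cong\bigoplus_\rho\ \bigoplus_{d\ge0}M_\rho(-d)^{\oplus m_{\rho,d}},
\qquad m_{\rho,0}=\dim_{\operatorname{End}(\rho)}\rho .
$$
*No two of the $M_\rho$ are isomorphic up to shift.*

For $W=1$ this is Auslander's algebraic McKay correspondence [Au]. When $|G|$ is invertible, it follows by combining Auslander's argument with the classical Chevalley–Shephard–Todd theorem. That reduction is unavailable when $S^W$ is singular.

For a reflection group with polynomial invariants, $S$ is the tensor product of $R$ and the coinvariant algebra. The next theorem extends this to every modular reflection group.

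**Theorem 3.** *Suppose that $\operatorname{char}k=p>0$ and $G=W$. There are an indecomposable graded $R$-module $M$ and a $G$-stable graded ideal $I\supset R_+S$ such that $C=S/I$ has the following properties.*

1. *$S\cong M\otimes_kC$ as graded $R$-modules, where $R$ acts on the first factor.*
2. *$C$ is an Artinian Gorenstein algebra.*
3. *The rank of $M$ is a power $p^e$, and $p^e[C]=[kG]$ in the Grothendieck group of $kG$-modules.*
4. *$R$ is a polynomial ring if and only if $e=0$.*

In particular, if $R$ is not polynomial, then every graded $R$-summand of $S$ has rank divisible by $p$.

**Corollary 4.** *Suppose that $\operatorname{char}k=p>0$. For any finite $G\subset\mathrm{GL}(V)$, the following are equivalent.*

1. *$R$ is weakly $F$-regular.*
2. *$R$ is a direct summand of $S$.*
3. *$S^W$ is a polynomial ring and $p\nmid[G:W]$.*
4. *$R$ is isomorphic to the invariant ring of a finite linear group of order prime to $p$.*

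The last result concerns nonlinear actions, including those in mixed characteristic.

**Theorem 5 (the Király–Lütkebohmert conjecture).** *Let $\sigma$ be an automorphism of prime order of a regular local ring $B$. Then $B^\sigma$ is regular if and only if the ideal $(\sigma b-b:b\in B)$ of the fixed scheme is principal.*

Király and Lütkebohmert [KL] proved sufficiency and conjectured necessity. Necessity was known for tame actions, in dimension one, and for the orders $2$ and $3$; see [KL].

### Method

A related use of the fixed scheme appears in Schröer's McKay correspondence for wild involutions [Sch, §§1–3]. He works with the family of orbits and divides by the equations of the fixed scheme, by blowing it up. He then proves a vanishing theorem one layer of the exceptional divisor at a time. No averaging is needed.

We too divide by equations of fixed schemes, although we use none of his results. The dual of the coordinate ring of the orbit family $\bigcup_g\operatorname{graph}(g)\subset V\times V$ is
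$$E=\operatorname{End}_R(S).$$
It is obtained from the skew group ring by dividing by equations of fixed hyperplanes. Removing these denominators one at a time gives a vanishing theorem on $\mathbb P(V/V^W)$, the exceptional fibre of the blow-up of the fixed scheme of $W$. Consequently, $E$ is generated over $S$ by $G$ and operators of negative degree.

The inductive step is a variant of the approximation method of Derksen and Sidman [DS], which they, Saito [Sa] and Bath [Ba] applied to hyperplane arrangements. The use of divided differences goes back to Chevalley [Cv]. We use no classification.

**Conventions.** We write $M(a)_d=M_{a+d}$. We use the Krull–Schmidt theorem for finitely generated graded $R$-modules. We also use that $S$ is finite over $R$, and that $R$ is polynomial if and only if $S$ is free over $R$ [Be, Chapter 6].

## 2. A vanishing theorem

In this section $S$ is any standard graded polynomial ring over a field $k$. Put $\mathfrak m=S_+$ and $L=\operatorname{Frac}S$.

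Let $U$ be a finite-dimensional $k$-vector space. A *pole datum* consists of a finite set $\mathcal A$ of pairwise nonproportional nonzero linear forms and, for each $\alpha\in\mathcal A$, a basis $(u_{\alpha,i})_i$ of $U$ with integers $m_{\alpha,i}\ge0$. For a height one prime $P\subset S$, put
$$
\Lambda(P)=
\begin{cases}
\bigoplus_i S_P\,\alpha^{-m_{\alpha,i}}u_{\alpha,i}&\text{if }P=(\alpha),\ \alpha\in\mathcal A,\\
S_P\otimes U&\text{otherwise.}
\end{cases}
$$
The *lattice* of the datum is $\Lambda=\bigcap_P\Lambda(P)\subset L\otimes U$.

Choose $N\ge\max m_{\alpha,i}$ and put $\theta=\prod_{\alpha}\alpha^N$. Then $S\otimes U\subset\Lambda\subset\theta^{-1}S\otimes U$, and inside the last module
$$
\Lambda=\bigcap_{\alpha\in\mathcal A}\ \bigoplus_i \theta^{-1}\alpha^{N-m_{\alpha,i}}S\,u_{\alpha,i}. \tag{2.1}
$$
Thus $\Lambda$ is a finitely generated graded module, with $U$ in degree zero. Its formation commutes with extending $k$ and adjoining variables.

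For a finitely generated graded $S$-module $Q$, the bound $\operatorname{reg}Q\le-1$ on Castelnuovo–Mumford regularity means
$$
H^i_{\mathfrak m}(Q)_d=0\qquad(i\ge0,\ d\ge-i). \tag{2.2}
$$
Equivalently, $\operatorname{Tor}^S_i(Q,k)_d=0$ for all $d\ge i$ [Ei, Chapter 4]. Hence the bound is unaffected by extending $k$ or adjoining variables, and it implies that $Q$ is generated in negative degrees.

A coherent sheaf $\mathcal F$ on projective space is *$c$-regular* if $H^j(\mathcal F(d))=0$ for all $j\ge1$ and $d\ge c-j$.

**Lemma 2.1.** *Let $k$ be infinite and let $\mathcal F$ be a coherent sheaf on $\mathbb P^r_k$. Let $\alpha_1,\dots,\alpha_s$ span the linear forms. Suppose that each multiplication map $\alpha_t:\mathcal F(-1)\to\mathcal F$ factors through a $c$-regular coherent sheaf $\mathcal F_t$. Then $\mathcal F$ is $c$-regular.*

*Proof.* We use induction on $r$, the case $r=0$ being trivial. Choose a hyperplane $H=\{x=0\}$ containing no associated point of $\mathcal F$ or of any $\mathcal F_t$. The restriction sequences show that the $\mathcal F_t|_H$ are $c$-regular. The factorizations restrict to $H$, so $\mathcal F|_H$ is $c$-regular by induction.

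Let $j\ge1$ and $d\ge c-j$. Since $H^j(\mathcal F|_H(d))=0$, the map
$$x:H^j(\mathcal F(d-1))\longrightarrow H^j(\mathcal F(d))$$
is surjective. It is also zero: $x$ is a linear combination of the $\alpha_t$, and the map induced by $\alpha_t$ factors through $H^j(\mathcal F_t(d))=0$. Hence $H^j(\mathcal F(d))=0$. ∎

**Proposition 2.2.** *For every pole datum, $Q=\Lambda/(S\otimes U)$ satisfies $\operatorname{reg}Q\le-1$.*

*Proof.* We use induction on $\sum m_{\alpha,i}$, simultaneously for all $k$ and $S$. Discard each $\alpha$ for which all $m_{\alpha,i}$ vanish. If none remains, then $Q=0$. By the base change remarks above, we may assume that $k$ is infinite and that $\mathcal A$ spans $S_1$. Put $n=\dim S_1$.

If $n=1$, then $Q$ is a sum of modules $\alpha^{-m}S/S$. It has finite length and lies in negative degrees, so (2.2) holds.

Suppose that $n\ge2$. By (2.1), the quotient $(\theta^{-1}S\otimes U)/\Lambda$ embeds in a sum of shifts of modules $S/(\alpha^j)$. These have no $\mathfrak m$-torsion. Therefore $H^0_{\mathfrak m}(\Lambda)=H^1_{\mathfrak m}(\Lambda)=0$. It follows that
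$$
H^0_{\mathfrak m}(Q)=0,\qquad H^1_{\mathfrak m}(Q)\hookrightarrow H^2_{\mathfrak m}(S)\otimes U.
$$
The last module vanishes in degrees $\ge-1$. This proves (2.2) for $i=0,1$.

For $i\ge2$ we have $H^i_{\mathfrak m}(Q)_d=H^{i-1}(\mathbb P^{n-1},\widetilde Q(d))$. It remains to show that $\widetilde Q$ is $(-1)$-regular.

Fix $\alpha\in\mathcal A$. Replace each $m_{\alpha,i}$ by $\max(m_{\alpha,i}-1,0)$, leaving the data at the other forms unchanged. Let $\Lambda^\alpha$ be the new lattice, and put $Q^\alpha=\Lambda^\alpha/(S\otimes U)$. Then
$$\alpha\Lambda\subset\Lambda^\alpha\subset\Lambda.$$
So multiplication by $\alpha$ factors as $Q(-1)\to Q^\alpha\to Q$. By induction, $\widetilde{Q^\alpha}$ is $(-1)$-regular. Lemma 2.1 completes the proof. ∎

## 3. The endomorphism ring

Return to $R=S^G$, and put $K=\operatorname{Frac}R=L^G$. Galois theory gives
$$\operatorname{End}_K(L)=\bigoplus_{g\in G}Lg=L\otimes_k kG.$$
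The ring $E=\operatorname{End}_R(S)$ consists of the operators $\varphi=\sum a_gg$ with $\varphi(S)\subset S$. Let $E_d$ be the space of those that raise degrees by $d$. We regard $S$ as a subring of $E$ by multiplication. For a coset $c\in G/W$, put $\varphi_c=\sum_{g\in c}a_gg$.

**Proposition 3.1.** *The left $S$-module $E$ is the lattice of a pole datum on $U=kG$. Moreover, $\varphi\in E$ implies $\varphi_c\in E$ for every $c\in G/W$.*

*Proof.* Let $\mathcal A$ contain one equation for each hyperplane fixed by a pseudo-reflection in $G$. For a height one prime $P$, put
$$E(P)=\{\varphi\in L\otimes kG:\varphi(S)\subset S_P\}.$$
Then $E=\bigcap_PE(P)$.

For $f\in S$, let $\hat f:G\to S_P$ be the function $g\mapsto g(f)$. Let $A(P)$ be the $S_P$-span of these functions. It is the $S_P$-algebra generated by the $\hat x$ with $x\in S_1$. Under the pairing
$$\Big\langle\sum a_gg,\ b\Big\rangle=\sum a_g\,b(g),$$
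the module $E(P)$ is the $S_P$-dual of $A(P)$.

Write $g\sim h$ if $gx-hx\in P$ for all $x\in S_1$. If $g\sim h$ and $g\ne h$, then $P$ contains a nonzero linear form $\alpha$. Thus $P=(\alpha)$ and $(hg^{-1}-1)S_1=k\alpha$. So $hg^{-1}$ is a pseudo-reflection with hyperplane $\alpha=0$. In particular, every equivalence class lies in one coset of $W$.

*The characteristic function $1_X$ of each class $X$ belongs to $A(P)$.* For $g\in X$ and $h\notin X$, choose $x\in S_1$ with $gx-hx\notin P$. The function
$$\frac{\hat x-hx}{gx-hx}\in A(P)$$
takes the value $1$ at $g$ and $0$ at $h$. Multiplying over all $h\notin X$ gives a function $b_g\in A(P)$ that is $1$ at $g$ and vanishes outside $X$. Then $1_X=1-\prod_{g\in X}(1-b_g)$.

It follows that $A(P)$ contains the characteristic function of each coset of $W$. Dually, $E(P)$ is stable under $\varphi\mapsto\varphi_c$. This proves the second assertion.

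If $P$ is not generated by a member of $\mathcal A$, all classes are singletons. Then $A(P)$ contains all functions $G\to S_P$, and $E(P)=S_P\otimes kG$.

Now let $P=(\alpha)$ with $\alpha\in\mathcal A$. Choose a representative $g_X$ of each class. For $x\in S_1$ and $g\in X$, the linear form $gx-g_Xx$ is a *scalar* multiple of $\alpha$. Hence
$$
\hat x=\sum_X(g_Xx)1_X+\alpha\gamma_x
$$
for some function $\gamma_x:G\to k$. So $A(P)$ is generated as an algebra by the $1_X$ and the $\alpha\gamma_x$.

Let $\Phi_j$ be the $k$-span of the products $1_X\gamma_{x_1}\cdots\gamma_{x_i}$ with $0\le i\le j$. Then
$$A(P)=\sum_{j\ge0}S_P\,\alpha^j\Phi_j.$$
The functions $1_X$ and $\gamma_x$ separate the points of $G$. Thus $\Phi_j$ is the space of all functions $G\to k$ for large $j$. Choose a basis $(u_i^*)$ adapted to the filtration $\Phi_0\subset\Phi_1\subset\cdots$, and let $m_i$ be the least $j$ with $u_i^*\in\Phi_j$. If $(u_i)$ is the dual basis of $kG$, then
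$$
A(P)=\bigoplus_iS_P\,\alpha^{m_i}u_i^*,\qquad E(P)=\bigoplus_iS_P\,\alpha^{-m_i}u_i .
$$
This is the required pole datum. ∎

The lattice grading on $E$ is its grading by the degree of operators. Propositions 2.2 and 3.1 therefore give the central fact of the paper.

**Corollary 3.2.** *As a left $S$-module, $E$ is generated by $G$ and homogeneous operators of negative degree.* ∎

Define a two-sided ideal of the finite-dimensional algebra $E_0$ by
$$\mathcal N=\sum_{d>0}E_dE_{-d}.$$

**Proposition 3.3.** *The inclusion $kG\subset E_0$ induces an isomorphism $k[G/W]\cong E_0/\mathcal N$.*

*Proof.* Corollary 3.2 gives $E_0=kG+\sum_{d>0}S_dE_{-d}$. Hence $kG\to E_0/\mathcal N$ is surjective.

Let $s$ be a pseudo-reflection with hyperplane $\alpha=0$. Then $\Delta_s=\alpha^{-1}(s-1)$ belongs to $E_{-1}$, so
$$s-1=\alpha\Delta_s\in\mathcal N. \tag{3.1}$$
The surjection therefore factors through $k[G/W]$.

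If $\varphi\in E_d$, then $\varphi_c\in E_d$ by Proposition 3.1, and so $\varphi_c(1)\in S_d$. We can thus define a linear map
$$
\varepsilon:E_0\to k[G/W],\qquad \varepsilon(\varphi)=\sum_c\varphi_c(1)\,c.
$$
On $kG$ this is the natural projection. If $\varphi\in E_{-d}$ with $d>0$, then all $\varphi_c(1)$ vanish. For $\psi\in E_d$ we have
$$(\psi\varphi)_c=\sum_{c'c''=c}\psi_{c'}\varphi_{c''},$$
so $\varepsilon(\psi\varphi)=0$. Hence $\varepsilon$ kills $\mathcal N$ and gives a left inverse of $k[G/W]\to E_0/\mathcal N$. ∎

## 4. The McKay correspondence and Broer's conjecture

**Proof of Theorem 2.** By Krull–Schmidt, write
$$
S\cong\bigoplus_{i=1}^t\ \bigoplus_{d\ge0}M_i(-d)^{\oplus m_{i,d}},\qquad m_{i,0}>0, \tag{4.1}
$$
where the $M_i$ are indecomposable and no two are isomorphic up to shift. Here $M_i$ is normalized to be the lowest of its shifts occurring in $S$.

The algebra $\operatorname{End}_R(M_i)_0$ is local. Let $D_i$ be its residue division algebra. The modules $M_i(-d)$ are pairwise nonisomorphic, so
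$$
E_0/\operatorname{rad}E_0\cong\prod_{m_{i,d}>0}\operatorname{Mat}_{m_{i,d}}(D_i).
$$
The image of $\mathcal N$ is an ideal, hence a product of some of these factors. We claim that they are exactly the factors with $d>0$.

For $d>0$, the projection onto a summand $M_i(-d)$ is a composite of two endomorphisms of $S$. The first has degree $-d$ and carries this summand onto a copy of $M_i$. The second has degree $d$ and carries it back. So the projection lies in $\mathcal N$.

Suppose that the image of $\mathcal N$ contained the factor $(i,0)$. Let $\iota:M_i\to S$ and $\pi:S\to M_i$ be the inclusion and projection of one summand. Some $\nu\in\mathcal N$ is then congruent to $\iota\pi$ modulo the radical, so $\pi\nu\iota$ is an automorphism of $M_i$.

Since $\operatorname{End}_R(M_i)_0$ is local, there are $d>0$, $\psi\in E_d$ and $\varphi\in E_{-d}$ for which $\pi\psi\varphi\iota$ is an automorphism. Then $\varphi\iota$ is a split injection $M_i(d)\to S$ of degree zero. This contradicts (4.1), and proves the claim.

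By Proposition 3.3,
$$
k[G/W]/\operatorname{rad}k[G/W]\ \cong\ E_0/(\mathcal N+\operatorname{rad}E_0)\ \cong\ \prod_{i=1}^t\operatorname{Mat}_{m_{i,0}}(D_i).
$$
Thus the indices $i$ correspond to the simple $k[G/W]$-modules. The $i$-th simple module has dimension $m_{i,0}$ over its endomorphism ring. ∎

**Proof of Theorem 1.** Suppose that $G=W$ and that there is an $R$-linear retraction $S\to R$. Its degree zero component is again a retraction, so $R$ is an indecomposable graded summand of $S$. The trivial group has only one simple module. By Theorem 2, every indecomposable graded summand of $S$ is therefore a shift of $R$. Hence $S$ is free over $R$, and $R$ is polynomial.

Conversely, suppose that $R$ is polynomial. Then $G=W$ by Serre's theorem [Se]. Also, $S$ has a homogeneous $R$-basis containing $1$, so $R$ is a direct summand. ∎

**Proof of Corollary 4.** We use two theorems of Hochster and Huneke. A direct summand of a polynomial ring is weakly $F$-regular [HH1, §4]. A weakly $F$-regular domain of finite type over a field is a direct summand of every module-finite extension [HH2]. These give (4)⇒(1) and (1)⇒(2).

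(2)⇒(3). Regard a graded retraction $S\to R$ as an element $\pi\in E_0$. For $g\in G$ we have $g\pi=\pi$, and hence $g\pi_c=\pi_{gc}$. By Proposition 3.1, the component $\pi_W$ lies in $E_0$. It maps $S$ into $S^W$. It is $S^W$-linear, being an $L$-linear combination of elements of $W$.

Put $\lambda=\pi_W(1)\in k$. Then
$$1=\pi(1)=\sum_c\pi_c(1)=[G:W]\lambda.$$
So $p\nmid[G:W]$, and $\lambda^{-1}\pi_W$ is a retraction onto $S^W$. By Theorem 1, $S^W$ is polynomial.

(3)⇒(4). By Maschke's theorem, $(S^W_+)^2$ has a graded $G/W$-stable complement $Y$ in $S^W_+$. Since $S^W$ is polynomial, $S^W=\operatorname{Sym}Y$. Thus $R=(\operatorname{Sym}Y)^{G/W}$. ∎

## 5. Arbitrary modular reflection groups

**Proof of Theorem 3.** Theorem 2 gives an identification $S=M\otimes_kT$. Here $M$ is indecomposable, and $T$ is a finite-dimensional graded vector space with $T_0=k$ and $T_{<0}=0$. It follows that $M_0=k$ and $M_{<0}=0$. We identify $M$ with the summand $M\otimes T_0$, which contains $1$.

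(1) We first show that $M_+=\bigoplus_{d>0}M_d$ is stable under $\operatorname{End}_R(M)$. Otherwise there are $d>0$, $f\in M_d$ and an endomorphism $\varphi$ of degree $-d$ with $\varphi(f)=1$. Let $\psi:M\to M$ be multiplication by $f$ in $S$, followed by projection onto $M$. Then $\varphi\psi(1)=1$. So $\varphi\psi$ is not nilpotent, and is a unit of the local Artinian ring $\operatorname{End}_R(M)_0$. This makes $M(-d)$ a summand of $M$, which is impossible.

Since $E=\operatorname{End}_R(M)\otimes\operatorname{End}_k(T)$, the subspace
$$I=M_+\otimes T$$
is $E$-stable. In particular, it is a $G$-stable ideal of $S$, and it contains $R_+S$. We have $C=S/I\cong T$, which proves (1).

Moreover, the graded homomorphism $E\to\operatorname{End}_k(C)$ is surjective. Every proper graded ideal of $S$ lies in $S_+$. Thus $I$ is the largest proper $E$-stable graded ideal, and does not depend on the identification $S=M\otimes T$.

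(2) The set $S_+E$ is a right ideal of $E$. Formula (3.1) and the identity $sg-1=(s-1)g+(g-1)$ show that $g-1\in S_+E$ for every $g\in G$. By Corollary 3.2,
$$E_{\ge0}\subset k+S_+E. \tag{5.1}$$

The inverse different $\operatorname{Hom}_R(S,R)$ is a graded reflexive $S$-module of rank one. Since $S$ is factorial, it is free on a homogeneous generator $J$. Thus $(a,b)\mapsto J(ab)$ is a perfect symmetric $R$-bilinear form on $S$. Taking adjoints gives a degree-preserving anti-automorphism of $E$ that fixes $S$ pointwise. Applying it to (5.1) gives
$$E_{\ge0}\subset k+ES_+.$$

Let $z\in C$ be a nonzero homogeneous socle element, of degree $j$. The last inclusion gives $E_{\ge0}z=kz$. Surjectivity of $E\to\operatorname{End}_k(C)$ gives $E_{\ge0}z=C_{\ge j}$. Hence $j$ is the top degree of $C$, and $C_j=kz$. So the socle is one-dimensional, and $C$ is Gorenstein.

(3) Put $r=\operatorname{rank}M$, and let $\eta\in kG$ be an idempotent. Decompose $\eta S$ and $(1-\eta)S$ into shifts of $M$. This gives an identification $S=M\otimes T$ in which $\eta$ acts only on $T$. Hence $\operatorname{rank}_R\eta S=r\dim_k\eta C$. By the normal basis theorem, $L\cong KG$ as a $KG$-module. Therefore
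$$r\dim_k\eta C=\dim_k\eta kG. \tag{5.2}$$
Taking primitive idempotents compares the multiplicities of all simple modules, and yields $r[C]=[kG]$.

Now let $\ell\ne p$ be a prime, and let $\eta$ be the averaging idempotent of a Sylow $\ell$-subgroup $H$. Then (5.2) shows that $r$ divides $[G:H]$, so $\ell\nmid r$. Thus $r$ is a power of $p$.

(4) If $r=1$, then $R\subset M\subset K\cap S=R$. So $S$ is free over $R$, and $R$ is polynomial. Conversely, if $S$ is free, its indecomposable graded summands have rank one. ∎

**Example 5.1.** Let $p\ge5$, and let $G=\mathfrak S_p$ act on $V=k^p/k(1,\dots,1)$. The stabilizer of the class of $(0,1,\dots,p-1)$ is generated by a $p$-cycle and contains no pseudo-reflection. By Serre's theorem on stabilizers [Se], $R$ is not polynomial.

The subgroup $H=\mathfrak S_{p-1}$ permutes the coordinates $x_i-x_p$. Thus $S$ is free over $S^H$, and $S^H$ is an $R$-summand of $S$ of rank $p$. Theorem 3 gives $M\cong S^H$ and $\dim_kC=(p-1)!$.

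## 6. Nonlinear actions of prime order

In this section $p$ is any prime, and there is no assumption on the characteristic. We again compute an endomorphism ring by dividing by an equation of the fixed divisor. For a group of prime order, the result is a free module, and no vanishing theorem is needed.

**Proposition 6.1.** *Let $B$ be a Noetherian factorial domain with an automorphism $\sigma$ of order $p$. Put $A=B^\sigma$ and $\mathfrak a=(\sigma b-b:b\in B)$. Let $f$ be a greatest common divisor of the elements of $\mathfrak a$, and put $\delta=f^{-1}(\sigma-1)$. Then*
$$\operatorname{End}_A(B)=\bigoplus_{i=0}^{p-1}B\,\delta^i.$$

*Proof.* Clearly $\delta\in\operatorname{End}_A(B)$. The ideal $\mathfrak a$ is $\sigma$-stable, so $\sigma(f)$ is a unit multiple of $f$. Put $L=\operatorname{Frac}B$ and $K=\operatorname{Frac}A$. Then
$$
\delta^i=\sum_{j\le i}c_{ij}\sigma^j,\qquad c_{ij}\in L,\quad c_{ii}\in B^\times f^{-i}.
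$$
Hence $1,\delta,\dots,\delta^{p-1}$ is an $L$-basis of $\operatorname{End}_K(L)$. For any $b_0,\dots,b_{p-1}\in B$, we also have
$$
\det(\delta^ib_l)=(\text{unit})\cdot f^{-p(p-1)/2}\det(\sigma^ib_l). \tag{6.1}
$$

We claim that for each height one prime $P$, the $b_l$ can be chosen so that (6.1) is a unit of $B_P$. This suffices. Indeed, if $\varphi=\sum a_i\delta^i$ preserves $B$, apply Cramer's rule to the equations $\varphi(b_l)=\sum_i a_i\delta^i(b_l)$. It gives $a_i\in B_P$ for every $P$, and so $a_i\in B$.

*Case 1: $f\notin P$.* Then $\mathfrak a\not\subset P$. For $0\le i<j<p$, the elements $\sigma^jb-\sigma^ib$ generate $\mathfrak a$, because $\sigma^{j-i}$ generates the group. The $p$ homomorphisms $B\to\kappa(P)$ induced by the $\sigma^i$ are therefore distinct. By Dedekind's lemma they are linearly independent. So we can choose the $b_l$ with $\det(\sigma^ib_l)\notin P$.

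*Case 2: $f\in P$.* Then $\sigma$ preserves $P$ and acts trivially on $\kappa(P)$. Let $v$ be the valuation at $P$. Choose $y\in B$ such that $z=\sigma y-y$ satisfies $v(z)=v(f)$. Let $u\in\kappa(P)^\times$ be the residue of $\sigma(z)/z$. Then
$$
\frac{\sigma^jy-y}{z}=\sum_{i=0}^{j-1}\frac{\sigma^iz}{z}\equiv1+u+\dots+u^{j-1}\pmod{PB_P}.
$$
The sum vanishes for $j=p$. So either $u=1$ and $\kappa(P)$ has characteristic $p$, or $u$ has multiplicative order $p$. In both cases the sum is nonzero for $0<j<p$.

It follows that $v(\sigma^jy-\sigma^iy)=v(f)$ for $0\le i<j<p$. Take $b_l=y^l$. The Vandermonde formula shows that (6.1) has valuation zero. ∎

**Proof of Theorem 5.** Keep the notation of Proposition 6.1, which applies because a regular local ring is factorial. If $\mathfrak a$ is principal, then $A$ is regular by [KL, Theorem 2].

Conversely, suppose that the local ring $A$ is regular. The ring $B$ is its integral closure in a finite separable extension, so $B$ is finite over $A$. Since $B$ is Cohen–Macaulay, it is free over $A$ by the Auslander–Buchsbaum formula. Its rank is $p\ge2$, and $1$ is part of a basis. Hence there are $\varphi\in\operatorname{End}_A(B)$ and $b\in B$ with
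$$\varphi(1)=0,\qquad\varphi(b)=1.$$
By Proposition 6.1, $\varphi=\sum a_i\delta^i$ with $a_i\in B$. Evaluating at $1$ gives $a_0=0$. Therefore
$$
f=f\varphi(b)=\sum_{i=1}^{p-1}a_i\,(\sigma-1)(\delta^{i-1}b)\in\mathfrak a .
$$
Since $\mathfrak a\subset(f)$, we conclude that $\mathfrak a=(f)$. ∎
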